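\documentclass[a4paper]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{prob}[teo]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}
\newtheorem{es}[teo]{Example}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\HH{{\mathcal H}}
\def\KK{{\mathcal K}}
\def\DD{{\mathcal D}}
\def\eps{\varepsilon}
\def\res{\mathbin{\llcorner}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title[Brakke Flows as Limits of Isotopies]
{A Compactness Property of Integral Varifolds and the Approximation
of Brakke Flows by Isotopies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
De~Giorgi suggested continuing the mean curvature flow through its
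singularities as a limit of evolutions which never change topology.
We show that this can be done by ambient isotopies, in every dimension
and codimension and for every initial integral varifold of finite
mass. One moves by the best approximation of the mean curvature among
the vector fields with a given Lipschitz bound, and lets the bound go
to infinity. A subsequence converges, for all times, to an integral
Brakke flow. This flow agrees with the classical one while the latter
is smooth and embedded, carries along every cycle contained in the
initial datum, and preserves homotopical spanning conditions.\\
The proof rests on an extension of Allard's compactness theorem to
first variations which converge only in the dual of $C^1$. The same
result gives a min--max theorem in isotopy classes, in arbitrary
dimension and codimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact $n$--dimensional submanifold of $\R^{n+m}$ and
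$\eta^M$ its squared distance function. Eminenti and
Mantegazza~\cite{EM} proved that the gradient flows of
$$
{\mathcal G}^\eps_k=\int_M 1+\eps\vert\nabla^k\eta^M\vert^2\,d\mu\,,
\qquad k>[n/2]+2\,,
$$
never become singular, and closed their paper with a question of
De~Giorgi (\cite{DG}, Congettura~3):

\smallskip

{\em Is the motion by mean curvature of $M$ the limit, as $\eps\to0$,
of these everywhere regular evolutions?}

\bigskip

A few comments help to isolate what is at stake.

Before the first singular time the answer is positive, by a theorem of
Bellettini, Mantegazza and Novaga~\cite{BMN}. The real purpose of the
question lies after that time. It is to obtain a weak mean curvature
flow, in any codimension, from approximations in which the submanifold
is only deformed and never cut or glued. The flows of
${\mathcal G}^\eps_k$ do this at the level of immersions. They need
regular initial data, and they do not preserve embeddedness.

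The standard weak notion is that of Brakke~\cite{Br}. If
$U\subset\R^{n+m}$ is open, a family $(\mu_t)_{t\geq0}$ of Radon
measures on $U$ is an {\em integral Brakke flow} when, for almost
every $t$, $\mu_t$ is the weight of an integral $n$--varifold $V_t$
with mean curvature $H$, the field $H$ is in
$L^2_{\rm loc}(d\mu_t\,dt)$, and
\begin{equation}\label{brakke}
\mu_t(\phi(\cdot,t))-\mu_s(\phi(\cdot,s))\leq
\int_s^t\!\!\int\bigl(-\phi\vert H\vert^2+\nabla\phi\cdot H
+\partial_t\phi\bigr)\,d\mu_\tau\,d\tau
\end{equation}
for all $0\leq s<t$ and all nonnegative
$\phi\in C^1_c(U\times[0,\infty))$. Since $\mu_t=0$ for $t>0$ always
satisfies this inequality, an existence theorem has content only if it
also says what survives.

Brakke's own construction accepts general initial data, but it
alternates the motion with non--injective Lipschitz deformations and
does not exclude the trivial solution. Kim and Tonegawa~\cite{KT}
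repaired this in codimension one, by following a partition of the
space (see~\cite{ST} for fixed boundaries). In higher codimension,
Ilmanen's elliptic regularization~\cite{Il} gives a nontrivial flow
when the initial datum is a cycle, or a chain with prescribed
boundary, with suitable coefficients~\cite{SW,Wh}. All these schemes
allow changes of topology. Buet, Leonardi, Masnou and
Sagueni~\cite{BLMS} keep only the diffeomorphisms in Brakke's scheme,
but then the rectifiability of the limit has to be assumed.\\
We are thus led to the following form of De~Giorgi's program.

\begin{prob}\label{problem}
Given an integral $n$--varifold $V_0$ of finite mass in $U$, find
isotopies $f^\eps_t$ of $U$ such that the images
$(f^\eps_t)_\#V_0$ converge, for all times, to an integral Brakke flow
which retains the topological information carried by $V_0$.
\end{prob}

We solve this problem, up to passing to a subsequence, for all
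$n,m\geq1$ (Theorems~\ref{main} and~\ref{survive}). The rule is to
move with the vector field closest to the mean curvature among those
with $\vert X\vert\leq\eps^{-1}$ and
$\vert\nabla X\vert\leq\eps^{-2}$. In particular, every compact
embedded submanifold has a Brakke flow which is a limit of embedded
submanifolds isotopic to it. The limit transports simultaneously all
the cycles carried by $V_0$, integral or modulo $p$. It is also
nontrivial in cases where the only obstruction to vanishing is
homotopical; for instance, it attains continuously certain
{\em contractible} polyhedra of $\R^4$ as initial data. To our
knowledge, neither the approximation by isotopies nor these
homotopical statements were available before.\\
We stress that our regularization is not the one by
${\mathcal G}^\eps_k$. The question for those particular functionals
is not settled here.

\smallskip

The approximations have no bound on the mean curvature. Their first
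variation is a bounded measure plus the divergence of a measure of
small mass, so Allard's compactness theorem~\cite{Al72} does not apply.
In Section~\ref{secvar} we prove that its conclusion holds anyway
(Theorem~\ref{compact}), and we deduce a min--max theorem in isotopy
classes. The monotonicity formula is of no use for this, because the
error can occur at arbitrarily many scales. We use instead two ideas
from the recent work on the anisotropic Michael--Simon inequality.
One is to project the stress tensor on $n$--planes~\cite{DP,FT}. The
other is to exclude concentrations of matrix fields with controlled
divergence by Fisher information estimates, as in the work of
Gennaioli and Rindler used in~\cite{FT}, and in~\cite{DGPR}.
Proposition~\ref{thin} is a result of that kind; we prove it in full,
as the form of the error term is essential for us. The integrality
argument goes back to Allard's constancy lemma~\cite{Al86}.\\
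Section~\ref{secflow} contains the construction of the flow and the
proofs of its properties. It ends with two open questions.

\section{The First Variation in the Dual of $C^1$}\label{secvar}

We put $N=n+m$ and identify an $n$--plane $P\subset\R^N$ with the
matrix of the orthogonal projection onto it. For matrices,
$A:B=\sum A_{ij}B_{ij}$ and $\vert A\vert^2=A:A$. Our convention is
$(\nabla X)_{ij}=\partial_jX_i$, and $\omega_k$ is the volume of the
unit ball of $\R^k$. An $n$--varifold $V$ in $U$ has weight
$\Vert V\Vert$ and first variation
$$
\delta V(X)=\int P:\nabla X(x)\,dV(x,P)\,,\qquad X\in C^1_c(U;\R^N)\,.
$$
It has mean curvature $H$ if
$\delta V(X)=-\int H\cdot X\,d\Vert V\Vert$. We refer to~\cite{Si}
for the general theory. We need two classical theorems on varifolds
whose first variation is a Radon measure.
\begin{itemize}
\item If the upper $n$--density of $\Vert V\Vert$ is positive
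$\Vert V\Vert$--almost everywhere, then $V$ is rectifiable
(Allard~\cite[5.5]{Al72}).
\item If $V$ is integral, its mean curvature is orthogonal to the
tangent plane $\Vert V\Vert$--almost everywhere
(Brakke~\cite[5.8]{Br}).
\end{itemize}

We begin with matrix fields on the torus $Q=\R^n/4\Z^n$; a bar denotes
the mean value on $Q$. For an $n\times n$ matrix $F$, with symmetric
part $F^s$ and skew part $F^a$, let
$$
\lambda(F)=\lambda_{\min}(F^s)-\vert F^a\vert\,,
$$
where $\lambda_{\min}$ is the least eigenvalue. The function $\lambda$
is concave, positively homogeneous of degree one and $2$--Lipschitz.

Given $\beta\in(0,1)$ and $u_0>0$, the divergence of
$\int^\infty du/u$ allows us to choose $u_1>u_0$ and $g\in C^2(\R)$
with
$$
g(u)=\beta u\ \text{ for }u\leq u_0\,,\qquad
0\leq g''(u)\leq\frac{\beta^3}{18n^2u}\ \text{ for }u\geq u_0\,,\qquad
g'(u)=1\ \text{ for }u\geq u_1\,.
$$
Then $g(u)\geq\max\{\beta u,u-u_1\}$ for $u\geq0$. We define
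$$
\Phi(F)=\min\{\lambda(F),\,g(\tr F)\}-\beta\vert F\vert\,.
$$
The Lipschitz constant of $\Phi$ is bounded in terms of $n$ alone.
Although $\Phi$ is not concave, it satisfies Jensen's inequality on
divergence free fields.

\begin{prop}\label{jensen}
If $F$ is a smooth matrix field on $Q$ with
$\sum_j\partial_jF_{ij}=0$ for every $i$, then
$\overline{\Phi(F)}\leq\Phi(\overline F)$.
\end{prop}

\begin{proof}
Let $F$ evolve by the heat equation, which preserves the constraint,
and set $u=\tr F$, $\rho=\vert F\vert$. We claim that near any point
$(x_0,t_0)$ with $t_0>0$ there is a $C^2$ function $\psi\geq\Phi(F)$
such that $\psi=\Phi(F)$ and $(\partial_t-\Delta)\psi\geq0$ at that
point.

Suppose that $\lambda(F)\leq g(u)$ or $u<u_0$ at $(x_0,t_0)$. Then,
near the matrix $F(x_0,t_0)$, the function $\Phi$ is touched from
above by a concave function, namely $\lambda-\beta\vert\cdot\vert$ in
the first case and $\Phi$ itself in the second. We take as $\psi$ a
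supporting affine function evaluated at $F$; it solves the heat
equation.

Otherwise $\lambda(F)>g(u)\geq\beta u>0$ at $(x_0,t_0)$. Hence $F^s$
is positive definite, $\vert F^s\vert\leq u$ and
$\vert F^a\vert\leq u$. It follows that $0<\rho\leq2u$ and that
$G=F/\rho$ satisfies $v\cdot Gv\geq\beta\vert v\vert^2/2$ for all $v$.
The constraint reads $G\nabla\rho=-\rho\dive G$, so
$$
\vert\nabla\rho\vert\leq\frac{2\sqrt n}{\beta}\,\rho\vert\nabla G\vert\,,
\qquad
\vert\nabla u\vert\leq\sqrt n\,(\vert\nabla\rho\vert+\rho\vert\nabla G\vert)
\leq\frac{3n}{\beta}\,\rho\vert\nabla G\vert\,.
$$
We take $\psi=g(u)-\beta\rho$. Since $(\partial_t-\Delta)u=0$ and
$(\partial_t-\Delta)\rho=-\rho\vert\nabla G\vert^2$, we find
$$
(\partial_t-\Delta)\psi=\beta\rho\vert\nabla G\vert^2-g''(u)\vert\nabla u\vert^2
\geq\Bigl(\beta-\frac{\beta^3}{9n^2}\,\frac{9n^2}{\beta^2}\Bigr)
\rho\vert\nabla G\vert^2=0\,,
$$
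which proves the claim.

Let $w$ solve the heat equation with initial datum $\Phi(F(\cdot,0))$.
By the claim, for $c>0$ the function $\Phi(F)-w+ct$ cannot have a
negative minimum on $Q\times[0,T]$. Thus $\Phi(F)\geq w$, and we
conclude by letting $t\to\infty$.
\end{proof}

The next estimate says that a nonnegative matrix field with controlled
divergence can concentrate only where it is degenerate. The constant
in front of $b$ does not depend on $\alpha$.

\begin{prop}\label{thin}
For every $\alpha>0$ there is $K=K(n,\alpha)$ with the following
property. Let $S$ be a measure on $Q$ with values in the nonnegative
symmetric matrices, and assume that $\vert S\vert(Q)\leq A$ and
\begin{equation}\label{divS}
\Bigl\vert\int\nabla Y:dS\Bigr\vert\leq A\Vert Y\Vert_\infty
+b\Vert\nabla Y\Vert_\infty\qquad\text{for all }Y\in C^1(Q;\R^n)\,.
\end{equation}
Then the density $S^{ac}$ of its absolutely continuous part satisfies
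$$
\int_Q\bigl(\lambda(S^{ac})-KA\bigr)^+\,dy\leq\alpha A+C_nb\,.
$$
\end{prop}

\begin{proof}
We may suppose that $A=1$, $b\leq1$ and $\alpha\leq1$. By the
Hahn--Banach and Riesz theorems there are measures $\sigma$ and $T$, of
total variation at most $1$ and $b$ respectively, such that
\begin{equation}\label{hb}
\int\nabla Y:dS=\int Y\cdot d\sigma+\int\nabla Y:dT\,.
\end{equation}
Mollification preserves this identity and all the bounds. By Fatou's
lemma we can therefore assume that $S$, $\sigma$ and $T$ are smooth.
Constant fields $Y$ show that $\overline\sigma=0$.

Let $\Gamma\in L^1(Q;\R^n)$ be the kernel of $\nabla\Delta^{-1}$ and
put $R_{ij}=\Gamma_j*\sigma_i$, so that $\dive R=\sigma$.
By~\eqref{hb}, the field $S-T+R$ is divergence free. Write
$\Gamma=\Gamma'+\Gamma''$ with $\Vert\Gamma'\Vert_{L^1}\leq\alpha$ and
$\vert\Gamma''\vert\leq\Lambda=\Lambda(n,\alpha)$, and let $R=R'+R''$
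accordingly. Then $\Vert R'\Vert_{L^1}\leq\alpha$ and
$\vert R''\vert\leq\Lambda$. Consider
$$
F'=S+2\Lambda I+R''\,,\qquad F=F'-T+R'\,.
$$
The field $F$ is divergence free,
$\Vert F-F'\Vert_{L^1}\leq b+\alpha$, and the superadditivity of
$\lambda$ gives $\lambda(F')\geq\lambda(S)\geq0$. Moreover
$\Vert F\Vert_{L^1}+\Vert F'\Vert_{L^1}\leq L$ for some
$L=L(n,\alpha)\geq2$.

We choose $\beta=\alpha/L$ and $u_0=\sqrt nL$ in the definition of
$\Phi$. As $\tr\overline F\leq u_0$, Proposition~\ref{jensen} yields
$$
\int_Q\Phi(F)\,dy\leq\beta\int_Q\tr F\,dy\leq\sqrt n\,\alpha\,,
\qquad\text{hence}\qquad \int_Q\Phi(F')\,dy\leq C_n(\alpha+b)\,.
$$
On the other hand $\tr F'\geq\lambda(F')\geq\lambda(S)\geq0$, so
$\Phi(F')\geq(\lambda(S)-u_1)^+-\beta\vert F'\vert$. Integrating, we
obtain $\int_Q(\lambda(S)-u_1)^+\leq(C_n+1)\alpha+C_nb$. It remains to
replace $\alpha$ with $\alpha/(C_n+1)$.
\end{proof}

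For multiples of the identity we get a version of Allard's constancy
lemma.

\begin{cor}\label{constancy}
Let $v_i\in L^1(Q)$ be nonnegative, and suppose that $S_i=v_iI\,dy$
satisfies the hypotheses of Proposition~\ref{thin} with $A$ fixed and
$b=b_i\to0$. Then $(v_i)$ is precompact in $L^1(Q)$.
\end{cor}

\begin{proof}
Mollifying at a scale so small that $v_i$ changes by less than $1/i$
in $L^1$, we can assume that all the terms in~\eqref{hb} are smooth.
That identity becomes $\nabla v_i=-\sigma_i+\dive T_i$, so
$$
v_i=\overline{v_i}-\sum_j\Gamma_j*(\sigma_i)_j+\Delta^{-1}\dive\dive T_i\,.
$$
The second term is precompact in $L^1$, being the convolution of a
bounded sequence with a fixed integrable kernel. The third tends to
zero in measure, since the Calder\'on--Zygmund operators
$\Delta^{-1}\partial_j\partial_l$ map $L^1$ into weak $L^1$. Thus
$(v_i)$ is precompact in measure. By Proposition~\ref{thin},
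$\limsup_i\int(v_i-KA)^+\leq\alpha A$ for every $\alpha>0$, so it is
also equi--integrable.
\end{proof}

We can now extend Allard's compactness theorem, which is the case
$b_j=0$ of the next statement.

\begin{teo}\label{compact}
Let $V_j$ be integral $n$--varifolds in $U$, converging to a varifold
$V$. Suppose that, for a constant $C$ and a sequence $b_j\to0$,
\begin{equation}\label{hyp}
\vert\delta V_j(X)\vert\leq C\Vert X\Vert_\infty+b_j\Vert\nabla X\Vert_\infty
\qquad\text{for all }X\in C^1_c(U;\R^N)\,.
\end{equation}
Then $V$ is an integral varifold.
\end{teo}

\begin{proof}
Let $\mu=\Vert V\Vert$. Clearly
$\vert\delta V(X)\vert\leq C\Vert X\Vert_\infty$, so $\delta V$ is a
measure.

\smallskip

{\em The first variations converge in the dual of $C^1$.} For a ball
$B\Subset U$ and a linear functional $\ell$, let $\Vert\ell\Vert_B$ be
the supremum of $\ell(X)$ over the fields $X\in C^1_c(B;\R^N)$ with
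$\vert X\vert\leq1$ and $\vert\nabla X\vert\leq1$. By the
Arzel\`a--Ascoli theorem, for each $c>0$ these fields are covered by
finitely many $C^0$--balls of radius $c$ centered at fields of the same
kind. We have $\delta V_j\to\delta V$ at the centers, so~\eqref{hyp}
gives $\limsup_j\Vert\delta V_j-\delta V\Vert_B\leq2Cc$. Hence
$\Vert\delta V_j-\delta V\Vert_B\to0$.

\smallskip

{\em Blow--up.} By the differentiation theorem for Radon measures, at
$\mu$--almost every $x$ we have
$\vert\delta V\vert(B_r(x))\leq C_x\mu(B_r(x))$ for small $r$, and
$\liminf_{r\to0}r^{-N}\mu(B_r(x))>0$. The latter property provides
radii $r_i\to0$ with
$\mu(B_{2r_i}(x))\leq2^{N+1}\mu(B_{r_i}(x))$. Fix such a point and
such radii, and set $\tau_i(y)=(y-x)/r_i$. Let $a_i>0$ be numbers for
which $a_ir_i^{-n}\mu(B_{2r_i}(x))$ is bounded. By scaling,
$$
\Vert\delta(a_i\tau_{i\#}V_j)\Vert_{B_2}\leq a_ir_i^{-n}\Bigl(
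\Vert\delta V_j-\delta V\Vert_{B_{2r_i}(x)}
+r_i\vert\delta V\vert(B_{2r_i}(x))\Bigr)\,.
$$
Choosing $j=j(i)$ large, we obtain varifolds
$W_i=a_i\tau_{i\#}V_{j(i)}$ such that, in $B_2$,
\begin{equation}\label{blow}
W_i-a_i\tau_{i\#}V\rightharpoonup0\,,\qquad
\Vert\delta W_i\Vert_{B_2}\to0\,.
\end{equation}
Each $W_i$ is carried by a rectifiable set $M_i$, on which its density
$\theta_i$ is a positive integer multiple of $a_i$.

\smallskip

{\em Projection.} Let $\chi(y)=\zeta(\vert y\vert)$, where $\zeta$ is
smooth, $0\leq\zeta\leq1$, $\zeta=1$ on $[0,1]$ and $\zeta=0$ on
$[3/2,\infty)$. The masses $\Vert W_i\Vert(\spt\chi)$ are bounded. For
a coordinate projection $\pi:\R^N\to\R^n$ with transpose $\pi^*$,
define a measure $S_i$ on $\R^n$ by
$$
\int\varphi\,dS_i=\int\varphi(\pi y)\,\chi(y)\,\pi P\pi^*\,dW_i(y,P)\,.
$$
Its support lies in the closed ball of radius $3/2$, so we can regard
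it as a measure on $Q$. For $Y\in C^1(Q;\R^n)$ and
$X(y)=\chi(y)\,\pi^*Y(\pi y)$,
$$
\delta W_i(X)=\int\nabla Y:dS_i+\int Y(\pi y)\cdot\pi P\nabla\chi\,dW_i\,.
$$
By~\eqref{blow}, $S_i$ satisfies the hypotheses of
Proposition~\ref{thin} with $A$ independent of $i$ and $b\to0$.

Let $J_\pi(P)$ be the Jacobian of $\pi$ on $P$. The eigenvalues of
$\pi P\pi^*$ lie in $[0,1]$ and their product is $J_\pi^2$, so
$\pi P\pi^*\geq J_\pi^2I$. By the area formula,
$\pi_\#(\chi J_\pi^2\Vert W_i\Vert)$ is absolutely continuous.
Therefore
\begin{equation}\label{lower}
\int\chi J_\pi^2\,dW_i\leq\int_Q\lambda(S_i^{ac})\,dy\,.
\end{equation}

\smallskip

{\em Rectifiability.} Suppose that $r^{-n}\mu(B_r(x))\to0$, and take
$a_i=r_i^n/\mu(B_{r_i}(x))$, which tends to infinity. Then
$\liminf_i\int\chi\,dW_i\geq1$. The measure $S_i$ is concentrated on
$\pi(M_i\cap\spt\chi)$, whose Lebesgue measure is at most
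$\Vert W_i\Vert(\spt\chi)/a_i\to0$. By Proposition~\ref{thin}, the
upper limit of the right side of~\eqref{lower} is at most $\alpha A$
for every $\alpha>0$, hence it is zero. By the Cauchy--Binet formula,
the sum of $J_\pi^2$ over all coordinate projections is $1$. We get
$\int\chi\,dW_i\to0$, a contradiction. So the upper density of $\mu$
is positive almost everywhere, and $V$ is rectifiable by Allard's
theorem.

\smallskip

{\em Integrality.} We may now also assume that $\tau_{i\#}V$ converges
to a plane with constant density $\theta>0$, the density of $V$ at
$x$. We take $a_i=1$, and choose coordinates in which $\pi$ is the
projection on this plane. By the area formula,
$\pi_\#(\chi J_\pi\Vert W_i\Vert)$ has density
$$
v_i(z)=\sum_{y\in M_i\cap\pi^{-1}(z)}\chi(y)\,\theta_i(y)\,.
$$
The varifold convergence of $W_i$ gives
$v_i\rightharpoonup\theta\zeta(\vert\cdot\vert)$ and
$$
\vert S_i-v_iI\,dz\vert(Q)\leq\int\chi\,\vert\pi P\pi^*-J_\pi I\vert\,dW_i\to0\,.
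$$
Thus Corollary~\ref{constancy} applies, and $v_i\to\theta$ strongly in
$L^1(\{\vert z\vert<1/2\})$. For almost every $z$ in this ball
$v_i(z)$ is an integer, unless $z$ is the projection of a point of
$M_i\cap\spt\chi$ at distance at least $1/2$ from the plane. The
measure of the set of these exceptional $z$ tends to zero. Hence
$\theta$ is an integer.
\end{proof}

\begin{es}
Let $V_j$ consist of the black cubes of a chessboard of mesh $1/j$ in
an $n$--plane. Then $\delta V_j(X)\to0$ for every fixed $X$, but the
limit has density $1/2$. So the uniformity in $X$ required
by~\eqref{hyp} cannot be dropped.
\end{es}

Theorem~\ref{compact} has a consequence for min--max problems. In the
theory of Almgren and Pitts~\cite{Alm,Pi}, tightening a family yields
a stationary varifold, and integrality comes from a separate almost
minimizing property. The same is true of the version with isotopies
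for surfaces in three--manifolds~\cite{CD}. We can see that tightening
is enough if it is done in the $C^1$ norm.

Let ${\mathcal N}\subset\R^N$ be a closed submanifold, ${\mathcal A}$
a compact metric space and ${\mathcal A}_0\subset{\mathcal A}$ a
closed, possibly empty, subset. Let $(V_a)_{a\in{\mathcal A}}$ be a
continuous family of integral $n$--varifolds in ${\mathcal N}$.
Consider the continuous families $(f_a)$ of diffeomorphisms of
${\mathcal N}$ which are homotopic to the identity relative to
${\mathcal A}_0$, and set
$$
w=\inf_{(f_a)}\ \max_{a\in{\mathcal A}}\ \Vert f_{a\#}V_a\Vert({\mathcal N})\,.
$$

\begin{cor}\label{minmax}
If $w>0$ and $w>\Vert V_a\Vert({\mathcal N})$ for all
$a\in{\mathcal A}_0$, then some sequence of varifolds of the form
$f_{a\#}V_a$ converges to an integral varifold of mass $w$ which is
stationary in ${\mathcal N}$.
\end{cor}

\begin{proof}
Let ${\mathcal X}$ be the set of smooth tangent fields on
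${\mathcal N}$ with $\vert X\vert\leq1$ and
$\vert\nabla X\vert\leq1$. We claim that for every small $\alpha>0$
some $W=f_{a\#}V_a$ has mass within $\alpha$ of $w$ and satisfies
$\delta W\geq-\alpha$ on ${\mathcal X}$.

If not, take a family $W_a=f_{a\#}V_a$ with masses at most $w+c$,
where $c<\alpha$ will be chosen below. A partition of unity on
${\mathcal A}$ gives a continuous family $X_a\in{\mathcal X}$,
vanishing on ${\mathcal A}_0$, with $\delta W_a(X_a)\leq0$ for all $a$
and $\delta W_a(X_a)\leq-\alpha$ wherever the mass is at least
$w-\alpha$. Let $\Pi$ be the nearest point projection on
${\mathcal N}$. For $h\leq h_0({\mathcal N})$ the maps
$\Pi\circ({\rm id}+hX_a)$ are diffeomorphisms of ${\mathcal N}$, and
they change the mass of $W_a$ by at most $h\,\delta W_a(X_a)+Ch^2$,
with $C=C({\mathcal N},w)$. The new masses are at most
$$
\max\{w+c-h\alpha,\ w-\alpha\}+Ch^2\,.
$$
This is less than $w$ if $h<1$, $Ch<\alpha/4$ and $c<h\alpha/2$, a
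contradiction.

Apply the claim with $\alpha=1/j$ and pass to a convergent
subsequence. The limit has mass $w$ and is stationary in
${\mathcal N}$. On fields normal to ${\mathcal N}$, the first
variations are bounded by $C\Vert X\Vert_\infty$. So~\eqref{hyp} holds
in $\R^N$, and the limit is integral.
\end{proof}

\section{Flows by Ambient Isotopies}\label{secflow}

Let $U\subset\R^N$ be open and let $V_0$ be an integral $n$--varifold
in $U$ of mass $E<\infty$. For $\eps\in(0,1/2)$ and a varifold $W$ of
finite mass we set
\begin{gather*}
\KK_\eps=\bigl\{X\in C^\infty_c(U;\R^N):\ \vert X\vert\leq\eps^{-1},\
\vert\nabla X\vert\leq\eps^{-2}\bigr\}\,,\\
\DD_W(X)=\delta W(X)+\frac12\int\vert X\vert^2\,d\Vert W\Vert\,.
\end{gather*}
If $W$ has mean curvature $H\in L^2$, then $\DD_W(X)$ differs by a
constant from $\frac12\int\vert X-H\vert^2\,d\Vert W\Vert$. The
functional $\DD_W$, however, is defined for every $W$.

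Put $t_i=i\eps^5$ and $f^\eps_0={\rm id}$. Once $f^\eps_{t_i}$ is
known, let $W_i=(f^\eps_{t_i})_\#V_0$, choose any $X_i\in\KK_\eps$
with
\begin{equation}\label{almost}
\DD_{W_i}(X_i)\leq\inf_{\KK_\eps}\DD_{W_i}+\eps^4\,,
\end{equation}
and define
$$
f^\eps_t=\bigl({\rm id}+(t-t_i)X_i\bigr)\circ f^\eps_{t_i}
\qquad\text{for }t\in[t_i,t_{i+1}]\,.
$$
Since $(t-t_i)\vert\nabla X_i\vert\leq\eps^3$, each $f^\eps_t$ is a
smooth diffeomorphism of $U$, equal to the identity outside a compact
subset. We have thus an isotopy, defined for all $t\geq0$, which keeps
the complement of $U$ fixed. Let $V^\eps_t=(f^\eps_t)_\#V_0$.

\begin{teo}\label{main}
Every sequence $\eps\to0$ has a subsequence along which
$$
\Vert V^\eps_t\Vert\to\mu_t\ \text{ for every }t\geq0\,,\qquad
V^\eps_t\to V_t\ \text{ for almost every }t\geq0\,,
$$
where $(\mu_t)$ is an integral Brakke flow in $U$, with associated
varifolds $V_t$ and $\mu_0=\Vert V_0\Vert$. Moreover, for every $t$,
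\begin{equation}\label{energy}
\mu_t(U)+\int_0^t\!\!\int\vert H\vert^2\,d\mu_\tau\,d\tau\leq E\,.
\end{equation}
\end{teo}

We first examine one step of the construction. The defect in the
equation ``velocity equals mean curvature'' is the linear functional
$$
\ell_i(Y)=\delta W_i(Y)+\int X_i\cdot Y\,d\Vert W_i\Vert\,,
$$
and we measure it by $e_i=\sup_{\KK_\eps}\ell_i$. Since $\KK_\eps$ is
symmetric, $e_i=-\inf_{\KK_\eps}\ell_i\geq0$.

\begin{prop}\label{step}
Let $c_i=1+2\Vert W_i\Vert(U)$. For all $Y\in C^1_c(U;\R^N)$ and all
nonnegative $\phi\in C^\infty_c(U)$,
\begin{align}
\vert\ell_i(Y)\vert&\leq\eps e_i\bigl(\Vert Y\Vert_\infty
+\Vert\nabla Y\Vert_\infty\bigr)\,,\label{s1}\\
\ell_i(X_i)&\leq-e_i+\eps c_i\,,\label{s2}\\
\ell_i(\phi X_i)&\leq\eps c_i\Vert\phi\Vert_\infty
+\eps e_i\Vert\nabla\phi\Vert_\infty\,.\label{s3}
\end{align}
\end{prop}

\begin{proof}
Inequality~\eqref{s1} follows from the definition of $e_i$, by
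homogeneity and approximation. For $Y\in\KK_\eps$, we
use $X_i+\eps^3(Y-X_i)\in\KK_\eps$ as a competitor in~\eqref{almost}
and get
$$
\eps^3\ell_i(Y-X_i)+\frac{\eps^6}{2}\int\vert Y-X_i\vert^2\,d\Vert W_i\Vert
\geq-\eps^4\,.
$$
As $\vert Y-X_i\vert\leq2/\eps$, this gives
$\ell_i(X_i)\leq\ell_i(Y)+\eps c_i$. Taking the infimum over $Y$
proves~\eqref{s2}.

For~\eqref{s3} we may assume $\Vert\phi\Vert_\infty=1$. Then
$(1-\phi)X_i/(1+\eps\Vert\nabla\phi\Vert_\infty)$ belongs to
$\KK_\eps$, so
$\ell_i((1-\phi)X_i)\geq-e_i(1+\eps\Vert\nabla\phi\Vert_\infty)$. We
subtract this from~\eqref{s2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For $t\in[t_i,t_{i+1})$ we write $W^\eps_t$, $X^\eps_t$, $e^\eps_t$ in
place of $W_i$, $X_i$, $e_i$, and we put
$$
D^\eps(t)=\int\vert X^\eps_t\vert^2\,d\Vert W^\eps_t\Vert+e^\eps_t\,.
$$
We work on an arbitrary bounded interval $[0,T]$ and use a diagonal
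argument at the end. Constants may depend on $T$, $E$, $N$ and the
test function, but not on $\eps$.

\smallskip

{\em Estimates.} Let $\phi=\phi(x,t)$ be smooth, with bounded
derivatives. For $t=t_i+s\leq t_{i+1}$, the area formula gives
$$
\Vert V^\eps_t\Vert(\phi)=\int\phi(x+sX_i,t)\,J_P(I+s\nabla X_i)\,dW_i(x,P)\,,
$$
where $J_P(I+B)=1+P:B+O(\vert B\vert^2)$ is the Jacobian on $P$. We
differentiate in $t$. Since $s\leq\eps^5$ and $X_i\in\KK_\eps$, we
obtain, up to an error bounded by $C\eps\Vert W_i\Vert(U)$,
\begin{align*}
\frac{d}{dt}\Vert V^\eps_t\Vert(\phi)
&\simeq\int\bigl(\partial_t\phi+\nabla\phi\cdot X_i+\phi\,P:\nabla X_i\bigr)\,dW_i\\
&=\ell_i(\phi X_i)+\int\bigl(-\phi\vert X_i\vert^2+P^\perp\nabla\phi\cdot X_i
+\partial_t\phi\bigr)\,dW_i\,,
\end{align*}
with $P^\perp=I-P$. For $\phi=1$, inequality~\eqref{s2} and Gronwall's
lemma yield
\begin{equation}\label{apriori}
\Vert V^\eps_t\Vert(U)+\int_0^tD^\eps(\tau)\,d\tau\leq E+C\eps\,.
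\end{equation}
For $\phi\geq0$ with compact support in $U\times[0,\infty)$, we
use~\eqref{s3} and~\eqref{apriori} to get, for $s<t$,
\begin{equation}\label{approxbrakke}
\Vert V^\eps_t\Vert(\phi)-\Vert V^\eps_s\Vert(\phi)\leq
\int_s^t\!\!\int\bigl(-\phi\vert X^\eps_\tau\vert^2
+P^\perp\nabla\phi\cdot X^\eps_\tau+\partial_t\phi\bigr)\,dW^\eps_\tau\,d\tau
+C\eps\,.
\end{equation}

\smallskip

{\em Convergence of the weights.} The same computation shows that, for
$0\leq\phi\in C^\infty_c(U)$, the derivative of
$t\mapsto\Vert V^\eps_t\Vert(\phi)$ is at most $C(1+D^\eps(t))$. These
functions are bounded, so by~\eqref{apriori} they have uniformly
bounded variation. We apply Helly's theorem to a countable dense set
of $\phi$. This gives a subsequence along which
$\Vert V^\eps_t\Vert\to\mu_t$ for every $t$. The varifolds $V^\eps_t$
and $W^\eps_t$ differ by a map which tends to the identity in $C^1$,
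so they have the same limits.

\smallskip

{\em Convergence of the varifolds.} By Fatou's lemma,
$\liminf_\eps D^\eps(t)<\infty$ for almost every $t$. Fix such a $t$
and any subsequence along which $D^\eps(t)$ is bounded.
By~\eqref{s1} and the Cauchy--Schwarz inequality, $W^\eps_t$
satisfies~\eqref{hyp}. By Theorem~\ref{compact}, all its limit points
are integral. Their weight is $\mu_t$, and an integral varifold is
determined by its weight. So $W^\eps_t$ converges, along every such
subsequence, to one and the same integral varifold $V_t$, which
depends measurably on $t$.

Let ${\bf d}$ be a distance inducing the convergence of varifolds of
mass at most $E+1$. We have shown that, for every $\Lambda$,
$$
{\bf d}(W^\eps_t,V_t)\,{\bf 1}_{\{D^\eps(t)\leq\Lambda\}}\to0
\qquad\text{for almost every }t\,.
$$
The set $\{D^\eps>\Lambda\}$ has measure at most $C/\Lambda$. Hence
$W^\eps_t\to V_t$ in measure with respect to $t$, and for almost every
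$t$ along a further subsequence.

\smallskip

{\em Convergence of the velocities.} We now have
$W^\eps_t\,dt\to V_t\,dt$, and $X^\eps$ is bounded in
$L^2(dW^\eps_t\,dt)$. By the weak compactness of measure--function
pairs~\cite[4.4.2]{Hu}, a subsequence of $X^\eps W^\eps_t\,dt$
converges to $H\,V_t\,dt$ for some $H\in L^2(dV_t\,dt)$, and the
integrals of $\phi\vert X^\eps\vert^2$ are lower semicontinuous for
continuous $\phi\geq0$. Both facts hold on every time interval, since
these measures are uniformly absolutely continuous in time. As $V_t$
is rectifiable, $H$ is a function of $(x,t)$ only. Integrating
\eqref{s1} in time and using~\eqref{apriori}, we find
$$
\int_0^T\delta V_t(Y(\cdot,t))\,dt=-\int_0^T\!\!\int H\cdot Y\,d\mu_t\,dt
\qquad\text{for all }Y\in C^1_c(U\times[0,T];\R^N)\,.
$$
Thus $H(\cdot,t)$ is the mean curvature of $V_t$ for almost every $t$,
and $P^\perp H=H$ by Brakke's theorem. Passing to the limit
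in~\eqref{approxbrakke} and~\eqref{apriori}, we obtain~\eqref{brakke}
and~\eqref{energy}. The case of $C^1$ test functions follows by
approximation.
\end{proof}

We turn to the question of what survives in the limit. Let
$M\subset U$ be relatively closed and countably $n$--rectifiable. If
$M$ is a $C^1$ submanifold near $x$, a {\em meridian} at $x$ is the
boundary of a small $m$--disk transversal to $M$ at $x$. We say that
$M$ {\em spans} a homotopy class of continuous maps from a closed
$m$--manifold into $U$ if it meets the image of every map in the
class. Conditions of this type are used to formulate Plateau's
problem~\cite{HP}, with $U$ the complement of the boundary frame.

\begin{teo}\label{survive}
Let $(\mu_t)$ be a flow given by Theorem~\ref{main}.
\begin{enumerate}
\item Let $Z$ be a rectifiable $n$--chain with coefficients in $\Z$ or
$\Z_p$, without boundary in $U$, such that $\Vert Z\Vert\leq\mu_0$.
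Then there are cycles $Z_t$ of the same kind, with $Z_0=Z$ and
$\Vert Z_t\Vert\leq\mu_t$ for every $t$, such that for $s<t$ the cycle
$Z_t-Z_s$ bounds in $U$ a chain of mass at most $E\sqrt{t-s}$.
\item If $\mu_0=\HH^n\res M$ and $M$ spans a homotopy class, then
$\spt\mu_t$ spans it for every $t$. Moreover, along some sequence
$t\to\infty$, the varifolds $V_t$ converge to an integral varifold,
stationary in $U$, whose support spans it too.
\item We have $\mu_t\to\mu_0$ as $t\to0$ in each of the following
cases:
\begin{enumerate}
\item $\mu_0$ is the supremum of the measures $\Vert Z\Vert$ of
countably many cycles as in~{\rm(1)};
\item $\mu_0=\HH^n\res M$ and, near $\HH^n$--almost every point of
$M$, this set is a $C^1$ submanifold whose meridians are not
null--homotopic in $U\setminus M$.
\end{enumerate}
\end{enumerate}
\end{teo}

\begin{proof}
The map $(\tau,x)\mapsto f^\eps_\tau(x)$ is Lipschitz on bounded time
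intervals. By~\eqref{apriori} and the Cauchy--Schwarz inequality, the
$(n+1)$--dimensional volume swept by $V_0$ between the times $s$ and
$t$, counted with multiplicity, is at most
\begin{equation}\label{sweep}
(1+C\eps)\int_s^t\!\!\int\vert X^\eps_\tau\vert\,d\Vert W^\eps_\tau\Vert\,d\tau
\leq(E+C\eps)\sqrt{t-s}\,.
\end{equation}

(1) The cycles $Z^\eps_t=(f^\eps_t)_\#Z$ satisfy
$\Vert Z^\eps_t\Vert\leq\Vert V^\eps_t\Vert$. By the homotopy formula,
$Z^\eps_t-Z^\eps_s$ bounds in $U$ a chain whose mass is controlled
by~\eqref{sweep}. Rectifiable chains with bounded mass and bounded
boundary mass form a compact set in the local flat topology, in which
the mass is lower semicontinuous~\cite[4.2.17, 4.2.26]{Fe}. By the
Arzel\`a--Ascoli theorem, a further subsequence of $Z^\eps_t$
converges for all $t$, and the limits have the stated properties.

(2) Let $\gamma:\Sigma\to U$ be a smooth map in the class. Take $r>0$
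so small that the closed $r$--neighborhood $\Omega$ of
$\gamma(\Sigma)$ lies in $U$. If $\vert v\vert<r$, the map
$(f^\eps_t)^{-1}\circ(\gamma+v)$ is homotopic to $\gamma$, hence its
image meets $M$. So the ball $B_r\subset\R^N$ is contained in the
image of
$$
(f^\eps_t(M)\cap\Omega)\times\Sigma\ni(x,q)\mapsto x-\gamma(q)\,.
$$
The area formula gives
$\omega_Nr^N\leq\Vert V^\eps_t\Vert(\Omega)\,{\rm Vol}(\gamma)$, where
${\rm Vol}(\gamma)$ is the $m$--volume of the map $\gamma$. As
$\Omega$ is compact, the same inequality holds for $\mu_t$ and for all
weak limits of these measures. Their supports meet $\Omega$ for every
small $r$, hence they meet $\gamma(\Sigma)$. Continuous maps are
treated by approximation. Finally, by~\eqref{energy} there are times
$t\to\infty$ at which $V_t$ is integral and
$\int\vert H\vert^2\,d\mu_t\to0$. Along a subsequence, $V_t$ converges
to a stationary varifold, which is integral by Theorem~\ref{compact}.

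(3) Let $\nu$ be a weak limit of $\mu_t$ along a sequence $t\to0$.
By~\eqref{brakke} we have $\nu\leq\mu_0$. In case~(a), part~(1) and
lower semicontinuity give $\nu\geq\Vert Z\Vert$ for each of the
cycles, so $\nu=\mu_0$.

In case~(b), fix a point of $M$ as in the hypothesis. Use coordinates
$(y,z)\in\R^n\times\R^m$ centered there, with $\{z=0\}$ tangent to
$M$, and let $C_r=\{\vert y\vert\leq r,\ \vert z\vert\leq r\}$. For
small $r$, the set $M\cap C_r$ is a graph on which
$\vert z\vert<r/2$, and none of the spheres
$$
S_{y,\rho}=\{y\}\times\partial B^m_\rho\,,\qquad
\vert y\vert\leq r\,,\quad r/2<\rho<r\,,
$$
is null--homotopic in $U\setminus M$. Let
$\Theta=\bigcup_{\tau\leq t}f^\eps_\tau(M)$.

If $S_{y,\rho}$ does not meet $\Theta$, then
$(f^\eps_\tau)^{-1}(S_{y,\rho})$, for $0\leq\tau\leq t$, is a homotopy
in $U\setminus M$. So $(f^\eps_t)^{-1}(S_{y,\rho})$ is not
null--homotopic there, and the disk $\{y\}\times B^m_\rho$ must meet
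$f^\eps_t(M)$. Consequently, if $G$ is the set of $y\in B^n_r$ which
are not in the projection of $f^\eps_t(M)\cap C_r$, then
$G\times(r/2,r)$ lies in the image of $\Theta$ under the
$1$--Lipschitz map $(y,z)\mapsto(y,\vert z\vert)$. By~\eqref{sweep},
$$
\frac r2\,\HH^n(G)\leq\HH^{n+1}(\Theta)\leq(E+C\eps)\sqrt t\,.
$$
Since $\Vert V^\eps_t\Vert(C_r)\geq\omega_nr^n-\HH^n(G)$, letting
$\eps\to0$ we obtain
$$
\mu_t(C_r)\geq\omega_nr^n-\frac{2E\sqrt t}{r}\,,
\qquad\text{hence}\qquad\nu(C_r)\geq\omega_nr^n\,.
$$
But $\mu_0(C_r)=(1+o(1))\,\omega_nr^n$ as $r\to0$. So the density of
$\nu$ with respect to $\mu_0$ equals $1$ almost everywhere.
\end{proof}

\begin{rem}
When $m=1$, we can apply the proof of~(1) to a finite partition of $U$
into sets whose perimeter measures are bounded by $\mu_0$. We get
partitions which are $1/2$--H\"older continuous in time, in $L^1$, and
whose perimeter measures are bounded by $\mu_t$. This is the central
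nontriviality property in~\cite{KT,ST}.

Case~(3b) goes beyond homology. Neuzil~\cite{Ne} constructed a
piecewise linear dunce hat $M\subset\R^4$ whose complement is not
simply connected. By general position, the fundamental group of the
complement is normally generated by the meridians. These are all
conjugate up to inversion, because $M$ has a single open $2$--cell, so
none of them is null--homotopic. The flow therefore attains the
initial datum $M$ continuously, although $M$ is contractible and
carries no nonzero $2$--cycle, with any coefficients.
\end{rem}

In the regular case we recover the classical evolution. The squared
distance function is the natural test function for proving this, as
in Ambrosio and Soner~\cite{AS}.

\begin{cor}\label{classical}
Let $U=\R^N$ and let $(M_t)_{0\leq t<T}$ be a smooth mean curvature
flow of compact embedded $n$--submanifolds without boundary. If $V_0$
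is $M_0$ with density one, then the submanifolds $f^\eps_t(M_0)$ are
smooth and embedded for all $t\geq0$, and every limit flow satisfies
$\mu_t=\HH^n\res M_t$ for all $t<T$.
\end{cor}

\begin{proof}
The first statement holds because $f^\eps_t$ is a diffeomorphism. For
the second, we work on a compact subinterval of $[0,T)$ and set
$\eta=\frac12{\rm dist}(\cdot,M_t)^2$, which is smooth near $M_t$.
Consider a nearby point $p+d\,\xi$, with $p\in M_t$ and $\xi$ a unit
normal vector, and let $\kappa_1,\dots,\kappa_n$ be the principal
curvatures at $p$ in the direction $\xi$. At this point
$\partial_t\eta=-d\sum\kappa_i$, and the eigenvalues of
$\nabla^2\eta$ are $1$, with multiplicity $m$, and
$-d\kappa_i/(1-d\kappa_i)$ (see~\cite{AS}). The trace on an $n$--plane
$P$ is at least the sum of the $n$ smallest eigenvalues. Therefore
$\partial_t\eta-P:\nabla^2\eta\leq C\eta$ for small $d$.

Let $\phi$ be a smooth function, equal to $\eta$ near $M_t$, positive
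off $M_t$ and constant outside a compact set. Then
$\partial_t\phi-P:\nabla^2\phi\leq C\phi$ everywhere, for every $P$.
As the mass is bounded, a cut--off at infinity lets us use $\phi$
in~\eqref{brakke}, and we get
$$
\mu_t(\phi)\leq\int_0^t\!\!\int(\partial_t\phi-P:\nabla^2\phi)\,dV_\tau\,d\tau
\leq C\int_0^t\mu_\tau(\phi)\,d\tau\,.
$$
Hence $\spt\mu_t\subset M_t$.

Now apply Theorem~\ref{survive}(1) to the cycle modulo $2$ defined by
$M_0$. By the constancy theorem, $Z_t$ is a sum of connected
components of $M_t$. By continuity in $t$, it is the sum of all of
them. So $\mu_t\geq\HH^n\res M_t$. Testing the first variation of
$V_t$ with fields normal to $M_t$ shows that its mean curvature is the
classical one. Then~\eqref{energy} gives
$$
\mu_t(\R^N)\leq\HH^n(M_0)-\int_0^t\!\!\int_{M_\tau}\vert H\vert^2\,d\HH^n\,d\tau
=\HH^n(M_t)\,,
$$
and the two measures coincide.
\end{proof}

The choice of the regularization enters at two places. The bound on
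$\nabla X$ makes the flow an isotopy, and its reaction $\ell_i$ is
small precisely in the dual of $C^1$, where Theorem~\ref{compact}
applies. In addition, this reaction only dissipates energy:
by~\eqref{s2} its size is paid for by the decrease of the area, and
by~\eqref{s3} it keeps its sign, up to a small error, after
localization. The penalization in ${\mathcal G}^\eps_k$, in contrast,
stores energy, and we know of no estimate forcing that energy to
vanish after a singularity.

\bigskip

Two questions remain. The first is De~Giorgi's original one, for the
functionals ${\mathcal G}^\eps_k$ beyond the singular time. The second
concerns uniqueness. By Corollary~\ref{classical}, the whole family
$\Vert V^\eps_t\Vert$ converges as long as the classical flow is smooth
and embedded, while afterwards we have used subsequences.

\smallskip

{\em If the tolerance in~\eqref{almost} and the time step are sent to
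zero before $\eps$, does the construction select a single Brakke flow
for each initial submanifold?}

\end{document}
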